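# Continuum many non-isomorphic complemented translation invariant subspaces of $L_p(\mathbb T)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bourgain, Rosenthal and Schechtman found uncountably many non-isomorphic complemented translation invariant subspaces of $L_p$ of the Cantor group, $1<p<\infty$, $p\ne2$. We settle the corresponding problem for the circle by showing that there the number of isomorphic types is exactly $2^{\aleph_0}$. The spectra we use are unions of two-dimensional arithmetic progressions and do not depend on $p$. The resulting spaces are classified completely, up to isomorphism and up to complemented embedding, by the lengths of the progressions. The construction can be carried out on every infinite compact abelian group.

*Subject classification.* Primary 46B03, 43A15; Secondary 46E30, 42A45.
*Key words.* Idempotent multiplier, complemented subspace, tensor product, girth.

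**Contents**

0. Introduction
1. Arrays and subspaces of $X_p\otimes X_p$
2. Arrays as sets of characters
3. The arrays associated with a sequence of graphs
4. The behavior of an embedding on the rows
5. The isomorphic classification of the spaces $L_r^{\Lambda(\xi)}$
6. Final remarks and open problems

References

## 0. Introduction

Our aim is to count the Banach spaces which occur as ranges of idempotent Fourier multipliers on the circle. Let $G$ be a compact abelian group with dual $\Gamma$. For $\Lambda\subset\Gamma$ let $L_p^\Lambda(G)$ be the closed span of $\Lambda$ in $L_p(G)$. For $1\le p<\infty$ these are the closed translation invariant subspaces, and $L_p^\Lambda(G)$ is complemented exactly when the orthogonal projection $P_\Lambda$ is bounded on $L_p(G)$, [Ru].

To each sequence of integers $\xi=(\xi_k)$ with $0\le\xi_k\le k$ we will attach a set $\Lambda(\xi)\subset\mathbb Z$ such that $P_{\Lambda(\xi)}$ is bounded for all $1<p<\infty$. We will prove that for $p\neq 2$
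$$L_p^{\Lambda(\xi)}(\mathbb T)\ \text{ is isomorphic to }\ L_p^{\Lambda(\zeta)}(\mathbb T)\quad\text{if and only if}\quad\sup_k|\xi_k-\zeta_k|<\infty .$$
For $p<2$ the first space does not even embed in the second unless $\sup_k(\xi_k-\zeta_k)<\infty$. The same can be done with any infinite compact abelian group in place of $\mathbb T$.

The earlier examples which concern us start from Rosenthal's space $X_p$, [R]. Schechtman [S] obtained infinitely many complemented subspaces of $L_p$ from its tensor powers. Bourgain, Rosenthal and Schechtman [BRS] obtained $\aleph_1$ of them by a transfinite construction, and Alspach [A] determined which of their spaces are isomorphic. The ordinal method has since been extended to other function spaces (see [KMS]). Even without translation invariance, $\aleph_1$ is the best published lower bound known to us.

The spaces of [BRS] can be realized as translation invariant subspaces over the Cantor group. This leaves the question, which as far as we know goes back to that paper, whether $L_p(\mathbb T)$ has uncountably many non-isomorphic complemented translation invariant subspaces. The difficulty is that the transfinite construction uses finite subgroups of the dual, and $\mathbb Z$ has no nontrivial ones. An arithmetic progression can stand in for a finite subgroup, but the estimate for the projection then loses a constant factor at each stage. We therefore use only two stages and find all of our examples inside $X_p\otimes X_p$.

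We record the two inequalities on which the construction rests. The constants in both depend only on $p$.

**Theorem 0.1** (Rosenthal, [R, Theorem 3]). *If $2<p<\infty$ and $(f_n)$ is a finite sequence of independent mean zero random variables, then*
$$\Big\|\sum f_n\Big\|_p\sim\max\Big\{\Big(\sum\|f_n\|_p^p\Big)^{1/p},\Big(\sum\|f_n\|_2^2\Big)^{1/2}\Big\}.$$

**Proposition 0.2** ([S]; [A, Proposition 1.3]). *Let $2<p<\infty$. Let each of $(x_n)$ and $(y_m)$ be a sequence of independent mean zero real random variables of norm one in $L_p$, and put $w_n=\|x_n\|_2$, $w_m'=\|y_m\|_2$. Then the norm of $\sum a_{nm}x_n\otimes y_m$ in $L_p$ of the product measure is equivalent to the largest of*
$$\Big(\sum_{n,m}|a_{nm}|^p\Big)^{1/p},\qquad\Big(\sum_n\Big(\sum_m|a_{nm}w_m'|^2\Big)^{p/2}\Big)^{1/p},$$
$$\Big(\sum_m\Big(\sum_n|a_{nm}w_n|^2\Big)^{p/2}\Big)^{1/p},\qquad\Big(\sum_{n,m}|a_{nm}w_nw_m'|^2\Big)^{1/2}.$$

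Thus every set of pairs $(n,m)$ determines a complemented subspace of $X_p\otimes X_p$. Block diagonal and triangular sets were examined in [A, Section 6]; they give complemented subspaces of $X_p$ and copies of the whole space, respectively. In Section 1 we set up notation for arbitrary sets, which we call arrays. In Section 2 we transfer the corresponding spaces to $L_p(G)$.

Section 3 contains the construction. Each column of one of our arrays is a copy of the vertex set of a finite graph, and each row has an integer level. The edges of the graph are encoded by a lack of information: a row determines the level of a lower row in the same column precisely when the two vertices are not adjacent.

In Section 4 we show that for $p<2$ a good embedding must send rows essentially to rows, and rows of high level to rows of high level. The image of a row cannot carry information which the row itself lacks. In Section 5 this is used to extract an injective graph homomorphism from the embedding, which a choice of graphs of large girth rules out. Section 6 lists some questions which remain.

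From now on $2<p<\infty$, $q$ is the conjugate index, $r$ stands for either of $p,q$, and
$$\sigma=\frac1q-\frac12=\frac12-\frac1p .$$
Scalars are complex, $\mathbb N=\{1,2,\dots\}$, and dual groups are written additively. The symbols $\varepsilon_s$ denote independent random signs, and $\sim$ denotes equivalence with constants depending only on $p$. Other terminology is as in [LT].

## 1. Arrays and subspaces of $X_p\otimes X_p$

It is convenient to describe the four expressions in Proposition 0.2 by partitions and weights, in the manner of [AT].

**Definition 1.1.** An *array* is a set $E\subset I\times J$, where $I$ and $J$ are disjoint countable sets. Its *rows* and *columns* are the nonempty sets $E\cap(\{i\}\times J)$ and $E\cap(I\times\{j\})$, which we identify with $i$ and $j$. Let $\mathcal P_0,\mathcal P_R,\mathcal P_C,\mathcal P_H$ be the partitions of $E$ into singletons, into rows, into columns, and into one block. Given a weight $w:E\to(0,1]$, put
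$$W_0=1,\qquad W_R=W_C=w,\qquad W_H=w^2 .$$
The letter $\nu$ will range over $\{0,R,C,H\}$. The space $X_p(E,w)$ is the completion of the finitely supported functions on $E$ under
$$\|x\|=\max_\nu\Big(\sum_{B\in\mathcal P_\nu}\Big(\sum_{e\in B}|x(e)|^2W_\nu(e)^2\Big)^{p/2}\Big)^{1/p},$$
and $X_q(E,w)$ is its dual.

Both spaces are reflexive, and the unit vectors $(u_e)$ are a 1-unconditional basis of each. For $B\in\mathcal P_\nu$ write
$$y[B]_\nu=\Big(\sum_{e\in B}|y(e)|^2W_\nu(e)^{-2}\Big)^{1/2},\qquad |y|_\nu=\Big(\sum_{B\in\mathcal P_\nu}y[B]_\nu^q\Big)^{1/q}.$$
By the Hahn–Banach theorem the norm of $X_q(E,w)$ is
$$\|y\|=\inf\Big\{\sum_\nu|y^\nu|_\nu:\ y=y^0+y^R+y^C+y^H\Big\}.$$
For $A\subset E$ we write $Ay$ for $1_Ay$. If $\mathcal B$ is a family of blocks, $\mathcal By$ is the restriction of $y$ to their union. Note that the span of $(u_e)_{e\in A}$ in $X_r(E,w)$ is isometric to $X_r(A,w)$.

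**Definition 1.2.** A *size function* for $E$ is a map $N:I\cup J\to\mathbb N$ with $N_i=N_j$ whenever $(i,j)\in E$. The *blow-up* of $E$ is the array
$$E^N=\{((i,\alpha),(j,\alpha')):(i,j)\in E,\ 1\le\alpha,\alpha'\le N_i\}.$$
We give such an entry the weight $N_i^{-\sigma}$ and denote the resulting spaces by $X_r(E^N)$.

The next two lemmas contain the elementary estimates which we need.

**Lemma 1.3.**

1. *For every finite sequence $(y_s)$ and every $\nu$,*
$$\mathbb E\Big|\sum_s\varepsilon_sy_s\Big|_\nu\le\Big(\sum_{B\in\mathcal P_\nu}\Big(\sum_sy_s[B]_\nu^2\Big)^{q/2}\Big)^{1/q}\le\Big(\sum_s|y_s|_\nu^q\Big)^{1/q}.$$
*For $\nu=H$ the middle term is $(\sum_s|y_s|_H^2)^{1/2}$.*
2. *If $A_1,\dots,A_m\subset E$ are disjoint and each block of $\mathcal P_\nu$ meets at most $\eta m$ of them, then*
$$\frac1m\sum_{l=1}^m|A_ly|_\nu\le\eta^\sigma m^{-1/2}|y|_\nu .$$

*Proof.* Each $y\mapsto y[B]_\nu$ is a Hilbertian seminorm and $1<q<2$. Hence (1) follows from Jensen's inequality and $\|\cdot\|_{\ell_2}\le\|\cdot\|_{\ell_q}$.

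For (2), Hölder's inequality gives $\sum_l(A_ly)[B]_\nu^q\le(\eta m)^{1-q/2}y[B]_\nu^q$ for each block $B$. Summing over $B$,
$$\frac1m\sum_l|A_ly|_\nu\le\Big(\frac1m\sum_l|A_ly|_\nu^q\Big)^{1/q}\le m^{-1/q}(\eta m)^\sigma|y|_\nu .\qquad\square$$

**Lemma 1.4.** *Suppose that the weight is a constant $w=N^{-\sigma}$, $N\in\mathbb N$. Let $M=N^2$, so that $M^{1/2}=w^2M^{1/q}$. Then the following hold in $X_q(E,w)$.*

1. *If $y$ is supported in one row or in one column, $\|y\|\le w^{-1}(\sum_e|y(e)|^2)^{1/2}$.*
2. *If $e_1,\dots,e_M$ lie in distinct rows and distinct columns, $\|\sum_s\pm u_{e_s}\|\ge M^{1/q}$.*

*Proof.* For (1) use $\|y\|\le\min\{|y|_R,|y|_C\}$. For (2), the vector with the same coefficients in $X_p(E,w)$ has norm $\max\{M^{1/p},wM^{1/p},w^2M^{1/2}\}=M^{1/p}$, and the pairing of the two vectors is $M$. $\square$

## 2. Arrays as sets of characters

In this section we show that the space of any blow-up is the range of an idempotent multiplier.

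**Proposition 2.1.** *For every infinite compact abelian group $G$ there is a prime $b$ with the following property. Let $E$ be an array and $\bar N$ a size function whose values are powers of $b$. To each size function $N\le\bar N$ whose values are powers of $b$ one can assign a set $\Lambda(N)\subset\Gamma$, increasing with $N$ and independent of $r$, so that $P_{\Lambda(N)}$ is bounded on $L_r(G)$ and $L_r^{\Lambda(N)}(G)$ is isomorphic to $X_r(E^N)$. The constants depend only on $r$. For $G=\mathbb T$ one can take $b=2$.*

We first treat a product group $\Omega=\prod_{v\in I\cup J}\Omega_v$. Let $\Delta_v$ be a set of $N_v$ characters of $\Omega_v$ of one of the following two kinds.

- $\Omega_v=\mathbb T$ and $\Delta_v=\{1,\dots,N_v\}$.
- $\Omega_v$ is finite and $\Delta_v$ is a coset which does not contain $0$.

In both cases the span $[\Delta_v]$ consists of mean zero functions, and we have

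(a) the norm of $P_{\Delta_v}$ on $L_p(\Omega_v)$ is bounded in terms of $p$;

(b) $[\Delta_v]$ has an orthonormal basis $(\phi_{v,\alpha})_{\alpha\le N_v}$ with $\|\sum_\alpha c_\alpha N_v^{-\sigma}\phi_{v,\alpha}\|_p\sim(\sum_\alpha|c_\alpha|^p)^{1/p}$.

In the first case (a) is the theorem of M. Riesz. For (b) we use the Marcinkiewicz–Zygmund inequality [Z, Chapter X, §7],
$$\|f\|_p^p\sim\frac1n\sum_{\alpha=1}^n|f(e^{2\pi i\alpha/n})|^p\qquad\text{for }f\in[z,\dots,z^n],$$
with $n=N_v$ and $\phi_{v,\alpha}(z)=n^{-1/2}\sum_{a=1}^n(ze^{-2\pi i\alpha/n})^a$. In the second case multiplication by a character turns $P_{\Delta_v}$ into the conditional expectation on an algebra with $N_v$ atoms of equal measure, and both assertions are clear.

**Lemma 2.2.** *Let $\Sigma=\bigcup_{(i,j)\in E}(\Delta_i+\Delta_j)\subset\widehat\Omega$.*

1. *In $L_p(\Omega)$ the functions $N_i^{-2\sigma}\phi_{i,\alpha}\otimes\phi_{j,\alpha'}$, indexed by $E^N$, are equivalent to the basis of $X_p(E^N)$.*
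2. *$P_\Sigma$ is bounded on $L_p(\Omega)$.*
3. *Suppose that for each $v$, $D_v$ is an operator on $[\Delta_v]$ of norm at most 2 in both the $L_p$ and the $L_2$ norm. Then the operator which equals $D_i\otimes D_j$ on each $[\Delta_i+\Delta_j]$ is bounded on $L_p^\Sigma(\Omega)$.*

*Proof.* Put $x_{v,\alpha}=N_v^{-\sigma}\phi_{v,\alpha}$. By Theorem 0.1 and (b),
$$\Big\|\sum_{i\in I}\sum_\alpha c_{i,\alpha}x_{i,\alpha}\Big\|_p\sim\max\Big\{\Big(\sum|c_{i,\alpha}|^p\Big)^{1/p},\Big(\sum|c_{i,\alpha}|^2N_i^{-2\sigma}\Big)^{1/2}\Big\}.$$
Hence $(x_{i,\alpha})$ is equivalent to a sequence of independent symmetric real variables of $L_p$ norm one and $L_2$ norm $N_i^{-\sigma}$. The same holds for $J$. By Fubini's theorem, replacing one factor of a tensor product by an equivalent sequence produces an equivalent system. So Proposition 0.2 applies to the full system $(x_{i,\alpha}\otimes x_{j,\alpha'})$, $i\in I$, $j\in J$. This system is therefore unconditional, and (1) follows by restriction to $E^N$.

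For $f\in L_p(\prod_{i\in I}\Omega_i)$ let $f_i$ be the conditional expectation of $f-\int f$ on the $i$th coordinate. We have $\sum\|f_i\|_2^2\le\|f\|_2^2$ and $\sup\|f_i\|_\infty\le2\|f\|_\infty$. By interpolation $(\sum\|f_i\|_p^p)^{1/p}\le2\|f\|_p$. Theorem 0.1 and (a) now show that $P_If=\sum_iP_{\Delta_i}f_i$ is bounded. Define $P_J$ likewise. By Fubini's theorem $P_I\otimes P_J$ is bounded. Following it by the basis projection onto $E^N$ gives $P_\Sigma$, which proves (2).

Finally, as in [A, Lemma 2.5], Theorem 0.1 shows that $\bigoplus_{i\in I}D_i$ and $\bigoplus_{j\in J}D_j$ are bounded on the ranges of $P_I$ and $P_J$. Their tensor product is then bounded, and (3) follows. $\square$

To pass from a product of circles to $G$ we use Riesz products. This form of transference goes back to Meyer [Me]. For a related realization of an independent sum by an idempotent multiplier, on $H^1$ of the bidisc, see [RW].

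*Proof of Proposition 2.1.* We first take $r=p$.

Suppose that $\Gamma$ has bounded exponent. Then it is a direct sum of finite cyclic groups, and for some prime $b$ it contains an infinite direct sum of copies of $\mathbb Z/b$. So it contains a subgroup $\Gamma_0=\bigoplus_v\Gamma_v$ with $\Gamma_v=(\mathbb Z/b)^{1+\log_b\bar N_v}$. Let $\Delta_v\subset\Gamma_v$ consist of the vectors whose first coordinate is 1 and which vanish after the first $1+\log_bN_v$ coordinates. The projection $P_{\Gamma_0}$ is a conditional expectation, and its range is canonically $L_p(\Omega)$ with $\Omega=\prod_v\widehat{\Gamma_v}$. By Lemma 2.2 we can take $\Lambda(N)=\Sigma$.

Suppose now that $\Gamma$ does not have bounded exponent, and let $b=2$. Enumerate $I\cup J$ as $v=1,2,\dots$. Choose $\gamma_v\in\Gamma$ inductively so that $a\gamma_v$, $1\le a<4\bar N_v$, lies outside the finite set
$$\Big\{\sum_{u<v}a_u\gamma_u:|a_u|<4\bar N_u\Big\}.$$
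If $\Gamma$ has an element of infinite order, a large multiple of it will do. Otherwise the finite set generates a finite subgroup, of order $n$ say, and any element of order greater than $4n\bar N_v$ will do. The characters $\gamma(a)=\sum_va_v\gamma_v$, where $a$ is finitely supported and $|a_v|<2\bar N_v$, are then distinct. Put
$$\Lambda(N)=\{a\gamma_i+a'\gamma_j:(i,j)\in E,\ 1\le a,a'\le N_i\}.\tag{2.1.1}$$
This is $\gamma(\Sigma)$ for $\Omega_v=\mathbb T$ and $\Delta_v=\{1,\dots,N_v\}$.

Let $K_v$ be the Fejér kernel with coefficients $\widehat K_v(n)=(1-|n|/2\bar N_v)_+$, and let $\kappa(a)=\prod_v\widehat K_v(a_v)$. For each $n$ the kernel
$$\prod_{v\le n}K_v(\gamma_v(x)\bar z_v),\qquad x\in G,\ z\in\Omega,$$
is nonnegative and has integral one in each variable. It therefore defines contractions from $L_p(\Omega)$ to $L_p(G)$ and from $L_p(G)$ to $L_p(\Omega)$. On any given character these operators are eventually independent of $n$. So they converge strongly to contractions $U$ and $V$ with
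$$Uz^a=\kappa(a)\gamma(a),\qquad V\gamma(a)=\kappa(a)z^a\qquad(|a_v|<2\bar N_v\text{ for all }v),$$
and $U$ and $V$ annihilate all other characters.

By Bernstein's inequality the multiplier $n/2\bar N_v$ has norm at most $1/2$ on $[\Delta_v]$, both in $L_p$ and in $L_2$. Hence the multiplier $1/\widehat K_v$ has norm at most 2 there. By Lemma 2.2(3) the multiplier $D=1/\kappa$ is bounded on $L_p^\Sigma(\Omega)$. For $a\in\Sigma$ the operator $UD$ sends $z^a$ to $\gamma(a)$, and $DP_\Sigma V$ sends $\gamma(a)$ to $z^a$. The latter operator annihilates the characters outside $\Lambda(N)$. Thus $UD$ is an isomorphism of $L_p^\Sigma(\Omega)$ onto $L_p^{\Lambda(N)}(G)$, and $P_{\Lambda(N)}=UD^2P_\Sigma V$ is bounded.

In both cases we have found an orthonormal system $(\psi_e)_{e\in E^N}$, with the same linear span as $\Lambda(N)$, such that $(w(e)^2\psi_e)$ is equivalent in $L_p$ to the basis of $X_p(E^N)$. Being self-adjoint, $P_{\Lambda(N)}$ is bounded on $L_q(G)$. For $f$ in the span of $\Lambda(N)$,
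$$\|f\|_q\sim\sup\Big\{\Big|\int f\bar g\Big|:g\in L_p^{\Lambda(N)}(G),\ \|g\|_p\le1\Big\}.$$
Therefore $(w(e)^{-2}\psi_e)$ is equivalent in $L_q$ to the basis of $X_q(E^N)$. $\square$

**Remark 2.3.** On the circle one may take $\gamma_1=1$ and $\gamma_{v+1}=4\bar N_v\gamma_v$ in (2.1.1). The sets $\Lambda(N)$ then consist of positive integers, so the spaces lie in the Hardy space $H^r$.

## 3. The arrays associated with a sequence of graphs

Fix a prime $b$ and put $\eta_k=b^{-2k}$. We need a sequence of graphs such that no sizable part of one fits into another. Graphs of large girth are the usual source of such sequences. Erdős [E] proved that for every $g$ and every $\eta>0$ there is a finite graph, on $m$ vertices say, with no cycle of length at most $g$ and no independent set of more than $\eta m$ vertices.

**Lemma 3.1.** *There are integers $m_1<m_2<\cdots$ with $\eta_km_k\ge1$, and graphs $\mathcal G_k$ on $\{1,\dots,m_k\}$, with the following property. If $k'\ne k$ and a set $A$ of vertices of $\mathcal G_k$ admits an injection into $\mathcal G_{k'}$ which takes adjacent vertices to adjacent vertices, then $|A|\le\eta_km_k$.*

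*Proof.* Put $m_0=2$. Choose $\mathcal G_k$ with no cycle of length at most $m_{k-1}$ and no independent set of more than $\eta_km_k/2$ vertices. A forest is bipartite, so a set of vertices which contains no cycle has at most $\eta_km_k$ elements. In particular $\mathcal G_k$ has a cycle, and so $m_k>m_{k-1}$. Since a set of $m_{k-1}$ vertices contains no cycle, $m_{k-1}\le\eta_km_k$.

If $k'<k$, then $|A|\le m_{k'}\le\eta_km_k$. If $k'>k$, a cycle in $A$ would give a cycle of length at most $m_k$ in $\mathcal G_{k'}$. So $A$ contains no cycle, and again $|A|\le\eta_km_k$. $\square$

**Definition 3.2.** For $1\le l\le m_k$ let
$$S_{k,l}=\{l\}\cup\{s<l:\ s\text{ is not adjacent to }l\text{ in }\mathcal G_k\}.$$
Let $\mathcal T_k$ be the set of integer sequences $\mathbf n=(n_1,\dots,n_{m_k})$ with $m_k<n_1<\dots<n_{m_k}$. For $\mathbf n\in\mathcal T_k$ put
$$\rho(k,l,\mathbf n)=\big(k,l,(n_s)_{s\in S_{k,l}}\big).$$
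The array $E_k$ consists of the pairs
$$e(k,l,\mathbf n,t)=\big(\rho(k,l,\mathbf n),\,(k,\mathbf n,t)\big),\qquad 1\le l\le m_k,\quad\mathbf n\in\mathcal T_k,\quad t\in\mathbb N .$$
The row $\rho(k,l,\mathbf n)$ is said to have *position* $l$, *level* $n_l$ and *trace* $\{n_s:s\in S_{k,l}\}$.

Let $\Xi=\prod_{k\ge1}\{0,1,\dots,k\}$, ordered coordinatewise. For $\xi\in\Xi$ let $E_k(\xi)$ be the blow-up of $E_k$ by the constant size $b^{\xi_k}$. Put $E(\xi)=\bigcup_kE_k(\xi)$ and $X_r(\xi)=X_r(E(\xi))$. A row $(\rho,\alpha)$ of $E(\xi)$ inherits the position, level and trace of $\rho$.

Different parts $E_k(\xi)$ have no row or column in common. The index $t$ serves only to repeat each column infinitely often.

**Lemma 3.3.** *Each array $E(\xi)$ has the following properties.*

1. *Every column is finite, and there are finitely many rows of each level.*
2. *Every trace $\tau$ satisfies $|\tau|\le\min\tau$.*
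3. *Suppose that the rows $i,i'$ meet a common column of $E_k(\xi)$ and that $i$ has smaller level than $i'$. Then their positions are distinct. Either these positions are adjacent in $\mathcal G_k$, or the level of $i$ belongs to the trace of $i'$.*

*Proof.* A column of $E_k(\xi)$ has $m_kb^{\xi_k}$ entries. If $\rho(k,l,\mathbf n)$ has level $n$, then $m_k<n$ and its trace lies in $(m_k,n]$. As the trace has at most $m_k$ elements, (1) and (2) follow. In (3) the two rows come from $\rho(k,s,\mathbf n)$ and $\rho(k,l,\mathbf n)$ with the same $\mathbf n$ and with $s<l$. If $s$ and $l$ are not adjacent, then $s\in S_{k,l}$. $\square$

Property (2) says that the traces are Schreier sets. We use it through the following case of Pták's lemma [P], for which a direct proof is short.

**Lemma 3.4.** *Let $0=a_0<a_1<\cdots$ be integers and $V_u=(a_{u-1},a_u]$. For every $\epsilon>0$ and $u_0\geq 0$ there is a finitely supported probability measure $\pi$ on the integers $u>u_0$ such that*
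$$\pi\{u:\tau\cap V_u\ne\emptyset\}\le\epsilon$$
*for every nonempty $\tau\subset\mathbb N$ with $|\tau|\le\min\tau$.*

*Proof.* Take $d\ge2/\epsilon$. Choose successive nonempty finite sets $U_1<\dots<U_d$ beyond $u_0$ with $|U_{s+1}|\ge a_{\max U_s}$. Let $\pi$ spread mass $1/d$ uniformly over each $U_s$.

Given $\tau$, let $s$ be the first index, if any, such that $\tau$ meets $V_u$ for some $u\in U_s$. Then $|\tau|\le a_{\max U_s}$, so $\tau$ meets at most $a_{\max U_s}$ intervals. Each point of a later set $U_{s'}$ has mass at most $1/(d\,a_{\max U_s})$. The later sets thus contribute at most $1/d$ in all, and $U_s$ contributes at most $1/d$. $\square$

The positive half of the classification can be proved at once.

**Proposition 3.5.** *Each $X_r(\xi)$ is isomorphic to its square. If $\sup_k|\xi_k-\zeta_k|<\infty$, then $X_r(\xi)$ is isomorphic to $X_r(\zeta)$.*

*Proof.* By unconditionality, a finite partition of an array gives a direct sum decomposition of its space. Splitting $E(\xi)$ according to the parity of $t$ proves the first assertion.

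For the second we may assume that $\xi\le\zeta$, by comparing both with $\xi\wedge\zeta$. Put $d_k=b^{\zeta_k-\xi_k}$ and $d=\max_k d_k$. Cutting the ranges of $\alpha$ and $\alpha'$ into $d_k$ equal intervals divides $E_k(\zeta)$ into $d_k^2$ copies of $E_k(\xi)$. The residue of $t$ modulo $d_k^2$ divides $E_k(\xi)$ into $d_k^2$ copies of itself.

For each $s\le d^2$ collect the $s$th copies over all $k$ with $d_k^2\ge s$. This partitions each of $E(\xi)$ and $E(\zeta)$ into $d^2$ sets. Corresponding sets are related by a bijection which preserves rows and columns and changes the weights by a factor of at most $d^\sigma$. Hence they span isomorphic spaces. $\square$

## 4. The behavior of an embedding on the rows

We now work with the exponent $q$. By Lemma 1.4 the unit vectors in a row satisfy an upper $\ell_2$ estimate. Our first step is to deduce that their images under an operator are all controlled by the same measures. The argument is Maurey's change of density [Ma], applied to the four partitions simultaneously.

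**Lemma 4.1.** *Let $F$ be any weighted array and $L>0$. Let $(y_s)$ be a countable family in $X_q(F)$ such that $\|\sum c_sy_s\|\le L(\sum|c_s|^2)^{1/2}$ for all finite sums. Then there are measures $\mu_\nu$ on $\mathcal P_\nu$ of mass at most one, and a partition $F=F_0\cup F_R\cup F_C\cup F_H$, such that*
$$|\mathcal BF_\nu y_s|_\nu\le4L\,\mu_\nu(\mathcal B)^\sigma$$
*for all $s$, all $\nu$ and all $\mathcal B\subset\mathcal P_\nu$.*

*Proof.* Let $\mathcal M$ be the set of quadruples $\mu=(\mu_\nu)$ of nonnegative measures of mass at most one. It is convex and compact under pointwise convergence. Let $B_\nu(f)$ be the block of $\mathcal P_\nu$ which contains $f$, and put
$$g_\mu(f)=\sum_\nu W_\nu(f)^2\mu_\nu(B_\nu(f))^{2\sigma},\qquad\Phi(y,\mu)=\sum_{f\in F}\frac{|y(f)|^2}{g_\mu(f)} .$$
Here $0/0=0$ and $c/0=\infty$ for $c>0$.

Suppose that $\|y\|<2L$, and write $y=\sum y^\nu$ with $\sum|y^\nu|_\nu\le2L$. Take $\mu_\nu(B)=y^\nu[B]_\nu^q/|y^\nu|_\nu^q$. We have $2\sigma q=2-q$, so the inequality $|\sum c_\nu|^2/\sum g_\nu\le\sum|c_\nu|^2/g_\nu$ gives
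$$\Phi(y,\mu)\le\sum_\nu\sum_{B\in\mathcal P_\nu}\frac{y^\nu[B]_\nu^2}{\mu_\nu(B)^{2\sigma}}=\sum_\nu|y^\nu|_\nu^2\le4L^2 .$$

Now let $(\lambda_s)$ be a finitely supported probability vector and $y=(\sum\lambda_s|y_s|^2)^{1/2}$. Khintchine's inequality in each coordinate gives
$$\|y\|\le\sqrt3\,\mathbb E\Big\|\sum\varepsilon_s\lambda_s^{1/2}y_s\Big\|<2L .$$
Hence $\sum\lambda_s\Phi(y_s,\mu)=\Phi(y,\mu)\le4L^2$ for some $\mu\in\mathcal M$.

Because $0<2\sigma<1$, $g_\mu(f)$ is a concave function of $\mu$. Thus for finite $A\subset F$ and $\epsilon>0$ the functions
$$\mu\mapsto\sum_{f\in A}\frac{|y_s(f)|^2}{g_\mu(f)+\epsilon}$$
are continuous and convex. Each convex combination of them has minimum at most $4L^2$. By the minimax theorem, any finitely many of them are at most $4L^2$ at a common point. Letting $A$ and the finite set of indices increase and $\epsilon$ decrease, we obtain by compactness one $\mu\in\mathcal M$ with $\Phi(y_s,\mu)\le4L^2$ for all $s$.

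Put $f$ in $F_\nu$ if the $\nu$th term of $g_\mu(f)$ is the largest, breaking ties arbitrarily. Then
$$\sum_{B\in\mathcal P_\nu}\frac{(F_\nu y_s)[B]_\nu^2}{\mu_\nu(B)^{2\sigma}}\le4\Phi(y_s,\mu)\le16L^2 .$$
By Hölder's inequality $\sum_{B\in\mathcal B}(F_\nu y_s)[B]_\nu^q\le(16L^2)^{q/2}\mu_\nu(\mathcal B)^{1-q/2}$, which is the assertion. $\square$

For the rest of this section fix $k\in\mathbb N$ and $\xi,\zeta\in\Xi$. Put $N=b^{\xi_k}$, $w=N^{-\sigma}$ and $F=E(\zeta)$. Suppose that $T:X_q(E_k,w)\to X_q(\zeta)$ satisfies
$$\delta\|x\|\le\|Tx\|\le\|x\|\qquad\text{for all }x.\tag{T}$$
Write $y(l,\mathbf n,t)$ for the image of the unit vector at $e(k,l,\mathbf n,t)$. We will measure these vectors in a weaker lattice norm on $X_q(\zeta)$, which discounts the Hilbertian part:
$$\|y\|_*=\inf\Big\{|y^0|_0+|y^R|_R+|y^C|_C+w^2|y^H|_H:\ y=\sum_\nu y^\nu\Big\}.$$
Here $w$ is the weight of the domain, while the norms $|\cdot|_\nu$ are formed with the weights of $F$.

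**Lemma 4.2.** *For each row $\rho$ of $E_k$ there are a set $F_\rho\subset F$ and a measure $\mu_\rho$ of mass at most one on the rows of $F$ with the following properties. If $\rho(k,l,\mathbf n)=\rho$, $y_t=y(l,\mathbf n,t)$, and $\mathcal B$ is a set of rows of $F$, then*

1. $|\mathcal BF_\rho y_t|_R\le4w^{-1}\mu_\rho(\mathcal B)^\sigma$ *for all $t$;*
2. $\limsup_t\|y_t-F_\rho y_t\|_*\le4w$;
3. $\limsup_t\|\mathcal By_t\|_*\le8w$ *provided that $\mu_\rho(\mathcal B)\le N^{-2}$.*

*Proof.* By Lemma 1.4(1), Lemma 4.1 applies with $L=1/w$ to the images of all the unit vectors in the row $\rho$. Take $F_\rho=F_R$ and $\mu_\rho=\mu_R$. This gives (1), and also $\|F_Hy_t\|_*\le w^2|F_Hy_t|_H\le4w$.

Let $\nu$ be $0$ or $C$. For a finite set $\mathcal A\subset\mathcal P_\nu$ we have
$$|F_\nu y_t|_\nu\le|\mathcal Ay_t|_\nu+4w^{-1}\mu_\nu(\mathcal P_\nu\setminus\mathcal A)^\sigma .$$
The sequence $(y_t)$ is weakly null, and the union of $\mathcal A$ is finite by Lemma 3.3(1). So the first term tends to zero. The second is arbitrarily small for large $\mathcal A$. Hence $|F_\nu y_t|_\nu\to0$, and (2) follows. Finally (3) follows from (1) and (2), since $N^{-2\sigma}=w^2$. $\square$

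It is essential that $\mu_\rho$ depends only on $\rho$, and hence only on the coordinates $n_s$ with $s\in S_{k,l}$.

Let $Q_a$ denote restriction to the rows of $F$ of level greater than $a$. We next show that rows of high level cannot be sent into rows of bounded level. As in [A, Lemma 4.4], the estimate comes from testing the operator on a diagonal of the tensor product.

**Lemma 4.3.** *Suppose that $\delta>50w$. For every integer $a\ge0$ there is an integer $h(a)$ such that*
$$\liminf_t\|Q_a\,y(l,\mathbf n,t)\|_*\ge\delta/8$$
*for all $l$ and all $\mathbf n\in\mathcal T_k$ with $n_l\ge h(a)$.*

*Proof.* If not, the inequality fails for a sequence of pairs $(l_s,\mathbf n_s)$ whose rows $\rho_s$ have strictly increasing levels. By Lemma 4.2(2) we can choose $t_1<t_2<\cdots$ such that the vectors $y_s=y(l_s,\mathbf n_s,t_s)$ satisfy
$$\|Q_ay_s\|_*<\delta/8,\qquad\|y_s-F_{\rho_s}y_s\|_*<5w .$$
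The corresponding entries of $E_k$ lie in distinct rows and distinct columns. Write $y_s=v_s+z_s$ with $v_s=(1-Q_a)F_{\rho_s}y_s$. Then
$$|v_s|_R\le4/w,\qquad\|z_s\|_*<\epsilon:=\delta/8+5w .$$

The vectors $v_s$ are supported in one finite set of rows. Pass to a subsequence along which $v_s[B]_R$ converges for each of these rows $B$, and discard finitely many terms. We may then assume that $v_s[B]_R\le\beta_B$ for all $s$, where $(\sum_B\beta_B^q)^{1/q}\le5/w$.

Let $M=N^2$. By Lemma 1.3(1),
$$\mathbb E\Big\|\sum_{s\le M}\varepsilon_sv_s\Big\|\le5w^{-1}M^{1/2}=5wM^{1/q}.$$
Decompose each $z_s$ as in the definition of $\|\cdot\|_*$, and apply Lemma 1.3(1) to the four components. This gives
$$\mathbb E\Big\|\sum_{s\le M}\varepsilon_sz_s\Big\|\le3\epsilon M^{1/q}+\epsilon w^{-2}M^{1/2}=4\epsilon M^{1/q}.$$
On the other hand $\|\sum_{s\le M}\varepsilon_sy_s\|\ge\delta M^{1/q}$, by (T) and Lemma 1.4(2). Therefore $\delta\le5w+4\epsilon=\delta/2+25w$, contrary to the hypothesis. $\square$

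## 5. The isomorphic classification of the spaces $L_r^{\Lambda(\xi)}$

We can now state the main result.

**Theorem 5.1.** *Let $G$ be an infinite compact abelian group. There are sets $\Lambda(\xi)\subset\Gamma$, $\xi\in\Xi$, such that the following hold for every $1<r<\infty$, $r\ne2$.*

1. *$L_r^{\Lambda(\xi)}(G)$ is complemented in $L_r(G)$ and has an unconditional basis, with constants depending only on $r$.*
2. *$L_r^{\Lambda(\xi)}(G)$ is isomorphic to a complemented subspace of $L_r^{\Lambda(\zeta)}(G)$ if and only if $\sup_k(\xi_k-\zeta_k)<\infty$. The words "complemented subspace" may be replaced by "subspace" if $r<2$ and by "quotient" if $r>2$.*
3. *$L_r^{\Lambda(\xi)}(G)$ is isomorphic to $L_r^{\Lambda(\zeta)}(G)$ if and only if $\sup_k|\xi_k-\zeta_k|<\infty$.*

The theorem will be deduced from a quantitative statement about a single graph.

**Proposition 5.2.** *Let $k\in\mathbb N$, $\xi,\zeta\in\Xi$, $w=b^{-\sigma\xi_k}$ and $w'=b^{-\sigma\zeta_k}$. If $T:X_q(E_k,w)\to X_q(\zeta)$ satisfies* (T), *then $\delta\le104\,w/w'$.*

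*Proof.* We keep the notation of Section 4 and write $m=m_k$. Since $w'\le1$, we may assume that $\delta>50w$. We will select one column of $E_k$, cut down the images of its $m$ entries to disjoint sets of rows, and estimate the pieces from below and from above.

*Step 1: matching levels with intervals.* Put $a_0=0$ and $h_0=m$. Given $a_{u-1}$ and $h_{u-1}$, choose $h_u>h_{u-1}$ with $h_u\ge h(a_{u-1})$. Only finitely many rows of $E_k$ have level $h_u$. So we can choose $a_u>a_{u-1}$ such that
$$\mu_\rho\{\text{rows of level}>a_u\}\le\tfrac12N^{-2}\qquad\text{for every row }\rho\text{ of }E_k\text{ of level }h_u.\tag{5.2.1}$$
Let $V_u=(a_{u-1},a_u]$, and let $\mathcal B_u$ be the set of rows of $F$ whose trace meets $V_u$.

*Step 2: choosing the column.* Put $\epsilon=1/(2m^2N^2)$. By Lemmas 3.3(2) and 3.4 there are probability measures $\pi_1,\dots,\pi_m$ on $\mathbb N$, with successive finite supports, such that
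$$\pi_s\{u:i\in\mathcal B_u\}\le\epsilon\qquad\text{for every }s\text{ and every row }i\text{ of }F.$$
Choose $u_1<\dots<u_m$ independently with these distributions. Put $\mathbf n=(h_{u_1},\dots,h_{u_m})\in\mathcal T_k$ and $\rho_l=\rho(k,l,\mathbf n)$.

Write $s\prec l$ if $s<l$ and $s$ is adjacent to $l$ in $\mathcal G_k$. In that case $s\notin S_{k,l}$, so $\rho_l$ is independent of $u_s$. Integrating first in $u_s$, we get
$$\mathbb E\,\mu_{\rho_l}(\mathcal B_{u_s})=\mathbb E\sum_i\mu_{\rho_l}(\{i\})\,\pi_s\{u:i\in\mathcal B_u\}\le\epsilon .$$
We can therefore fix $u_1,\dots,u_m$ so that
$$\sum_{l=1}^m\sum_{s\prec l}\mu_{\rho_l}(\mathcal B_{u_s})\le\tfrac12N^{-2}.\tag{5.2.2}$$

Define
$$\mathcal R_l=\{\text{rows of }F\text{ with level in }V_{u_l}\}\setminus\bigcup_{s\prec l}\mathcal B_{u_s}.$$
These sets are disjoint. By (5.2.1) and (5.2.2), the rows of level greater than $a_{u_l-1}$ which are not in $\mathcal R_l$ have total $\mu_{\rho_l}$-measure at most $N^{-2}$. Lemmas 4.3 and 4.2(3) then give
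$$\liminf_t\|\mathcal R_l\,y(l,\mathbf n,t)\|_*\ge\delta/8-8w .$$
Fix $t$ so large that the vectors $y_l=y(l,\mathbf n,t)$ satisfy
$$\|\mathcal R_ly_l\|_*\ge\delta/8-9w,\qquad1\le l\le m.\tag{5.2.3}$$

*Step 3: the graph homomorphism.* We claim that if $k'\ne k$, a column of $E_{k'}(\zeta)$ meets rows from at most $\eta_km$ of the sets $\mathcal R_l$.

Let $A$ be the set of $l$ such that the column meets a row in $\mathcal R_l$. For $l\in A$ choose such a row $i_l$ and let $\varphi(l)$ be its position. If $s<l$ are in $A$, then $i_s$ has smaller level than $i_l$, because $V_{u_s}$ precedes $V_{u_l}$. By Lemma 3.3(3), $\varphi$ is injective.

Suppose moreover that $s\prec l$. The level of $i_s$ lies in $V_{u_s}$, and the trace of $i_l$ misses $V_{u_s}$ by the definition of $\mathcal R_l$. By Lemma 3.3(3) again, $\varphi(s)$ and $\varphi(l)$ are adjacent in $\mathcal G_{k'}$. Lemma 3.1 now gives $|A|\le\eta_km$, as claimed.

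*Step 4: the upper estimate.* Let $z=\sum_l\mathcal R_ly_l$. As in the usual diagonal argument [LT, Proposition 1.c.8],
$$z=\mathbb E\Big(\sum_l\varepsilon_l\mathcal R_l\Big)\Big(\sum_s\varepsilon_sy_s\Big).$$
The operators $\sum_l\varepsilon_l\mathcal R_l$ are contractions, and the $y_s$ are the images of the entries of one column. Hence $\|z\|\le m^{1/2}/w$ by Lemma 1.4(1). Write $z=\sum_\nu z^\nu$ with $\sum_\nu|z^\nu|_\nu\le2m^{1/2}/w$.

On $E_k(\zeta)$ the weight is $w'$. So the restriction $x$ of $z^C$ to $E_k(\zeta)$ satisfies $|x|_H\le|x|_C/w'$. Move $x$ from $z^C$ to $z^H$. We obtain a decomposition in which $z^C$ vanishes on $E_k(\zeta)$ and
$$\sum_\nu|z^\nu|_\nu\le\frac{4m^{1/2}}{ww'} .$$

Now apply Lemma 1.3(2) to the unions of the families $\mathcal R_l$. For $\nu=0$ and $\nu=R$ each block meets at most one of them, so we may take $\eta=\eta_k$. For $\nu=C$ we work in the array $F\setminus E_k(\zeta)$, and Step 3 allows $\eta=\eta_k$. For $\nu=H$ we take $\eta=1$. Since $\xi_k\le k$, we have $\eta_k^\sigma\le w^2$. As $\mathcal R_lz=\mathcal R_ly_l$, it follows that
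$$\frac1m\sum_{l=1}^m\|\mathcal R_ly_l\|_*\le w^2m^{-1/2}\sum_\nu|z^\nu|_\nu\le\frac{4w}{w'} .$$
Comparison with (5.2.3) gives $\delta/8\le9w+4w/w'\le13w/w'$. $\square$

*Proof of Theorem 5.1.* Let $b$ be the prime of Proposition 2.1. Apply that proposition to $\bigcup_kE_k$, with $\bar N=b^k$ and $N=b^{\xi_k}$ on the rows and columns of $E_k$, and call the resulting set $\Lambda(\xi)$. Then $L_r^{\Lambda(\xi)}(G)$ is complemented and isomorphic to $X_r(\xi)$. This proves (1).

Suppose that $\sup_k(\xi_k-\zeta_k)<\infty$. By Proposition 3.5, $L_r^{\Lambda(\xi)}(G)$ is isomorphic to $L_r^{\Lambda(\xi\wedge\zeta)}(G)$. The latter is a complemented subspace of $L_r^{\Lambda(\zeta)}(G)$, because $\Lambda(\xi\wedge\zeta)\subset\Lambda(\zeta)$.

Conversely, suppose that $X_q(\xi)$ embeds in $X_q(\zeta)$. Normalize the embedding to have norm one, and let $\delta>0$ be a lower bound for it. For each $k$ the entries of $E_k(\xi)$ with $\alpha=\alpha'=1$ span an isometric copy of $X_q(E_k,b^{-\sigma\xi_k})$. Proposition 5.2 gives
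$$b^{\sigma(\xi_k-\zeta_k)}\le104/\delta\qquad\text{for all }k,$$
so $\sup_k(\xi_k-\zeta_k)<\infty$. If $X_p(\xi)$ is isomorphic to a quotient of $X_p(\zeta)$, then $X_q(\xi)$ embeds in $X_q(\zeta)$ and the same conclusion holds. This proves (2). Assertion (3) follows from (2) and Proposition 3.5. $\square$

For $A\subset\mathbb N$ define $\xi^A\in\Xi$ by $\xi^A_k=k$ for $k\in A$ and $\xi_k^A=0$ otherwise. Then $\sup_k(\xi^A_k-\xi^B_k)<\infty$ if and only if $A\setminus B$ is finite.

**Corollary 5.3.** *For $1<r<\infty$, $r\ne2$, the space $L_r(\mathbb T)$ has exactly $2^{\aleph_0}$ isomorphic types of complemented translation invariant subspaces. There are $2^{\aleph_0}$ such subspaces, none isomorphic to a complemented subspace of another and, if $r<2$, none isomorphic to a subspace of another.*

*Proof.* Let $A$ run through an almost disjoint family of $2^{\aleph_0}$ infinite sets, and apply Theorem 5.1 to the sequences $\xi^A$. For the upper bound, $\mathbb Z$ has only $2^{\aleph_0}$ subsets. $\square$

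Johnson and Schechtman [JS] proved that the algebra of operators on $L_r$ has $2^{2^{\aleph_0}}$ closed ideals. Theorem 5.1 shows that idempotent multipliers already generate this many.

**Corollary 5.4.** *For $1<r<\infty$, $r\ne2$, the algebra of bounded operators on $L_r(\mathbb T)$ has $2^{2^{\aleph_0}}$ closed two-sided ideals which are generated by idempotent Fourier multipliers.*

*Proof.* Write $P_A=P_{\Lambda(\xi^A)}$ and let $Z_A$ be its range. For a free ultrafilter $\mathcal U$ on $\mathbb N$, let $\mathcal J_{\mathcal U}$ be the closed ideal generated by $\{P_B:B\notin\mathcal U\}$.

Suppose that $P_A\in\mathcal J_{\mathcal U}$. The sets outside $\mathcal U$ are closed under finite unions. So there are $B\notin\mathcal U$ and an operator $S$, factoring through a finite power of $Z_B$, with $\|P_A-S\|<1/\|P_A\|$. Then $P_AS$ is invertible on $Z_A$. By Proposition 3.5, $Z_A$ is isomorphic to a complemented subspace of $Z_B$. Hence $A\setminus B$ is finite and $A\notin\mathcal U$.

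Thus $\mathcal J_{\mathcal U}$ determines $\mathcal U$, and there are $2^{2^{\aleph_0}}$ free ultrafilters. $\square$

**Remark 5.5.** For $r=p>2$ the word "quotient" in Theorem 5.1(2) cannot be replaced by "subspace". By Definition 1.1 every $X_p(\xi)$ embeds in $(\sum\ell_2)_p$. If $\zeta$ is unbounded, choose $k_1<k_2<\cdots$ so that the numbers $N_s=b^{\zeta_{k_s}}$ satisfy $\sum1/N_s\le1$. Take one row of each $E_{k_s}(\zeta)$ and divide it into sets of $N_s$ entries. By Hölder's inequality the normalized indicators of these sets span $(\sum\ell_2)_p$ isometrically. Thus every $X_p(\xi)$ embeds in $X_p(\zeta)$.

## 6. Final remarks and open problems

The number of isomorphic types on the circle is now known, but several questions about the types themselves remain.

1. Our examples are distinguished without an ordinal index. Can a complemented translation invariant subspace of $L_r(\mathbb T)$ have an arbitrarily large countable index in the sense of [BRS]? In particular, is each of the spaces of [BRS] isomorphic to such a subspace?

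2. By Remark 5.5, for $p>2$ our non-Hilbertian examples all embed in one another. Do the complemented translation invariant subspaces of $L_p(\mathbb T)$ fall into uncountably many classes under mutual embeddability?

3. Rosendal [Ro] showed that every $K_\sigma$ equivalence relation is Borel reducible to the relation $\sup_k|\xi_k-\zeta_k|<\infty$ on $\Xi$; see [FG] for its earlier use in Banach space theory. The map $\xi\mapsto\Lambda(\xi)\in2^{\mathbb Z}$ is continuous. In view of [KL], Theorem 5.1 therefore shows that the ranges of idempotent multipliers on $L_r(\mathbb T)$ cannot be classified in a Borel way by the orbits of a Polish group action. What is the exact complexity of their isomorphism relation?

4. All of our spaces have unconditional bases. Is this true of every complemented translation invariant subspace of $L_r(\mathbb T)$?
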